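# The operator product expansion of the $\Phi^4_3$ model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wilson's operator product expansion is known for $\phi^4$ theories order by order in perturbation theory. We prove it for the $\Phi^4_3$ measure itself, at arbitrary coupling, on tori and in infinite volume. We construct all composite fields and expand their products to all orders, with coefficients that do not depend on the state. The remainders satisfy the nearest neighbour bounds conjectured by Abdesselam. We also determine the linear relations between the fields and construct a conserved stress tensor. The fields are defined by a preparation map.

## 1 – Introduction

We consider the Euclidean field obtained by removing the cut-offs in the probability measures
$$
\nu_{\epsilon,L,\mu}(d\phi)\propto\exp\Big(-\int_{\mathbb T_L}\tfrac\lambda4\phi^4+\tfrac{\mu_\epsilon}2\phi^2\Big)\gamma_{\epsilon,L}(d\phi),\qquad \mu_\epsilon:=\mu-3\lambda C_\epsilon(0)+6\lambda^2\int_{\mathbb R^3}C_\epsilon^3, \tag{1.1}
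$$
with $\lambda>0$, $\mu\in\mathbb R$, $L\geq1$ and $\mathbb T_L=\mathbb R^3/L\mathbb Z^3$. The kernel $C_\epsilon$ has Fourier symbol $\rho(\epsilon\xi)^2/(1+|\xi|^2)$, where $\rho\in C_c^\infty(\mathbb R^3,[0,1])$ is radial, non-increasing and equal to $1$ on the unit ball. The centred Gaussian measure $\gamma_{\epsilon,L}$ has the periodisation of $C_\epsilon$ for covariance.

We call **state** a weak limit in $\mathcal S'(\mathbb R^3)$ of a sequence $\nu_j=\nu_{\epsilon_j,L_j,\mu_j}$, with $\epsilon_j\to0$, $\mu_j\to\mu$, and $L_j$ either constant or tending to infinity, such that
$$
\sup_j\ \sup_{\psi\in\mathcal B}\ \sup_{0<t\leq1}\ t^{\frac12+\kappa}\big\|\phi\big(t^{-3}\psi(\cdot/t)\big)\big\|_{L^p(\nu_j)}<\infty \tag{1.2}
$$
for all $\kappa>0$, $p<\infty$ and all bounded sets $\mathcal B\subset\mathcal S(\mathbb R^3)$.

These are the usual $\Phi^4_3$ measures. For fixed $L$, Theorem 1 of Barashkov and Gubinelli's work [BG] gives the convergence of the exponential moments of all continuous functions of linear growth on the Besov space $\mathcal C^{-1/2-\kappa}$, hence a state. Their mass counterterm differs from $\mu_\epsilon$ by a bounded amount. Bounded shifts of the mass, and the agreement with the lattice and dynamical constructions, are discussed by Chandra, Gunaratnam and Weber in [CGW]. Moinat and Weber [MW] and Gubinelli and Hofmanová [GH] bound all moments of the local $\mathcal C^{-1/2-\kappa}$ norms uniformly in $L$. By a diagonal extraction, every infinite volume limit point of the torus measures is therefore a state. Our proofs use nothing but (1.1) and (1.2). They require neither a small coupling nor a mass gap.

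Wilson proposed in [Wi] that a field theory contains a composite field $[A]$ for each polynomial $A$ in $\phi$ and its derivatives. He proposed further that products of these fields have, inside correlation functions, short distance expansions
$$
[A_1](y+x_1)\cdots[A_k](y+x_k)\sim\sum_B c^B_{A_1\dots A_k}(x_1,\dots,x_k)\,[B](y). \tag{1.3}
$$
Zimmermann proved this at each order of perturbation theory in [Zi]. Keller and Kopper's work [KK] gave a proof based on Polchinski's flow equation [Po], and Hollands and Kopper showed in [HK] that the expansion converges at each fixed loop order.

The non-perturbative results that we know of concern mostly two-dimensional models. See Schrader [Sc] and Shen, Zhu and Zhu [SZZ] for polynomial interactions, Iagolnitzer and Magnen [IM] for the Gross–Neveu model, and Fröb and Cadamuro [FC] and Karrila, Virtanen and Webb [KVW] for the sine-Gordon model. Bostelmann [Bo] derived (1.3) in an axiomatic setting from a phase space condition. Abdesselam [Ab] formulated factorised nearest neighbour bounds for the remainder. He checked them for fractional free fields and conjectured that they are a general feature of field theories with gapped dimension spectrum.

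For $\Phi^4_3$, the square and the cube of the field and the field equation were obtained by Feldman and Rączka [FR]; see also [GH]. To our knowledge, the construction of general composite fields and the expansion (1.3) have remained open for this model. The measure is singular with respect to the free field. Even in the free theory, the cube and the higher powers are not random distributions, so only their correlations at distinct points can be expected to exist.

We construct here all the fields $[A]$ and prove (1.3) in every state. Give $\phi$ dimension $\frac12$ and each derivative dimension $1$. For points $x_i$ whose sizes and mutual distances are of order $r$, the result reads
$$
\Big\langle\Big(\prod_i[A_i](x_i)-\sum_{|B|+n\leq D}c^{B,n}_{\mathbf A}(\mathbf x)[B](0)\Big)\prod_j[B_j](y_j)\Big\rangle=O\Big(r^{D+\frac12-\sum_i|A_i|-\kappa}\Big)
$$
for all $D\in\frac12\mathbb N$ and $\kappa>0$. Here $c^{B,n}_{\mathbf A}$ is a polynomial in $(\lambda,\mu)$ of weighted degree $n$, the same for all states. The statements are Euclidean and the expansion is asymptotic; we make no claim about its convergence.

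We borrow the language of roots and preparation maps from Bailleul and Bruned's derivation [BB] of the renormalised form of a singular stochastic PDE. They factorise renormalisation as $M^\circ R$. The preparation map $R$, introduced by Bruned in [Br], acts only at the root of a tree, its adjoint commutes with grafting, and $M^\circ$ is multiplicative. Renormalising then amounts to replacing one local function by another.

For us the root is the point where a composite field sits. The part of $M^\circ$ is played by an operator $U$ that grafts the force of the model onto a functional and contracts pairs of fields. It is multiplicative, up to small errors, at scales below the distance between two roots. At larger scales we treat a cluster of points as a single root, and the subtractions made at that root are the terms of (1.3).

We use flow equations rather than regularity structures. The perturbative estimates follow the scheme of [Po, KK], with norms of the type used by Brydges and Slade [BS]. The passage to the measure uses the stochastic form of the flow surveyed in [BBD]. The splitting of the force into a truncated series and a remainder is borrowed from Duch [Du], Gubinelli and Meyer [GM] and Meyer [Me]. The new observation is that the moment bound (1.2) alone makes this remainder small to all orders.

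Section 2 introduces functionals and their norms. The preparation map is built in Section 3, where Proposition 5 expands an arbitrary root in composite fields and Corollary 7 handles products. The main result of that section is Theorem 9, which turns bounds on formal series into bounds on true expectations. Section 4 contains the main results. Theorem 10 constructs the fields, Theorem 11 is the expansion, Theorem 12 describes the linear relations between the fields, and Corollary 13 gives the stress tensor.

**Notation –** A hypothesis or conclusion involving $\kappa$ is meant for all small $\kappa>0$, and $\kappa$ may change from line to line. The constants in $\lesssim$ do not depend on $j$, on scales or on positions. We drop the index $j$ and take $\epsilon$ smaller than half of all the other lengths involved. On a torus all points lie in a fixed compact subset of $(-L/2,L/2)^3$, on which the constants may depend. Any configuration can be translated into that open cube.

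## 2 – Polynomial functionals and grafting

Let $\mathcal P$ be the algebra of polynomials in variables $Z_a$, $a\in\mathbb N^3$, with $Z:=Z_0$ and derivations $\partial_iZ_a=Z_{a+e_i}$. The monomial $A=Z_{a_1}\cdots Z_{a_k}$ has *degree* $k$ and *dimension* $|A|:=k/2+\sum|a_i|$. For $D\in\frac12\mathbb Z$ we denote by $\mathcal P_{\leq D}$ the span of the monomials of dimension at most $D$.

A *functional* is a finite sum $F(\varphi)=\sum_kF_k(\varphi^{\otimes k})$. The symmetric kernel $F_k$ is a finite sum of derivatives of measures on $(\mathbb R^3)^k$ with moments of all orders. It acts on smooth functions with polynomially bounded derivatives. We write $F^x(\varphi):=F(\varphi(x+\cdot))$, and identify $Z_a$ with the functional $\partial^a\varphi(0)$.

Denote by $\mathrm{co}_B(F)$ the coefficient of the monomial $B$ in the formal series $F\big(z\mapsto\sum_aZ_az^a/a!\big)$, and set
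$$
\pi_DF:=\sum_{|B|\leq D}\mathrm{co}_B(F)\,B .
$$
This is a projection onto $\mathcal P_{\leq D}$, equal to $0$ if $D<0$. In degree $k$ it replaces a test function by its Taylor polynomial at $0$ of order $\lfloor D-k/2\rfloor$.

Given integers $m,w$, a scale $t\in(0,1]$ and a finite set $X\subset\mathbb R^3$, set for a function $g$ on $(\mathbb R^3)^k$
$$
\|g\|_{t,X}:=\max_{|a_1|,\dots,|a_k|\leq m}\ \sup_z\ \frac{t^{k/2+|a|}\,|\partial^ag(z)|}{W_{t,X}(z)^w},\qquad W_{t,X}(z):=1+\max_i\frac{\mathrm{dist}(z_i,X)}t .
$$
Let $\|F\|_{t,X}$ be the sum of the dual norms of the kernels $F_k$. We omit $X$ when $X=\{0\}$. The following facts are immediate. The norm $\|F\|_{t,X}$ is submultiplicative, and it decreases when $t$ or $X$ increases. For $m$ large enough,
$$
\|A\|_t\leq t^{-|A|},\qquad\text{and}\qquad\|F\|_t\lesssim\|F\|_{t,X}\quad\text{if }X\subset\{|x|\leq t\}. \tag{2.1}
$$

We now decompose the covariance. Fix a smooth non-increasing function $\chi$ on $[0,\infty)$ with $\chi(0)=1$, $\chi'(0)<0$, and $\chi=0$ on $[1,\infty)$. For $t\in[2\epsilon,1]$ set
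$$
\theta_t:=\chi\big(t^2(1-\Delta)\big),\qquad C_t:=\theta_t(1-\Delta)^{-1},
$$
and interpolate affinely between $C_\epsilon$ and $C_{2\epsilon}$. Note that $C_1=0$, and that $\rho(\epsilon\,\cdot)=1$ on the support of the symbol of $\theta_t$. The kernel $Q_t:=-t\partial_tC_t$ has a non-negative symbol. This symbol equals $-2t^2\chi'(t^2+t^2|\xi|^2)$ for $t>2\epsilon$. For $t<2\epsilon$ it equals $4\epsilon t\,\rho(\epsilon\xi)^2(1-\chi(s))/s$, with $s=4\epsilon^2(1+|\xi|^2)$. In both cases it has the form $t^2q(t\xi)$ with $q$ in a bounded subset of $C_c^\infty$. So for all $a$ and $M$,
$$
|\partial^aQ_t(x)|\lesssim t^{-1-|a|}(1+|x|/t)^{-M}. \tag{2.2}
$$

For a kernel $Q$ set $\mathcal L_QF(\varphi):=\frac12F''(\varphi)[Q(z-z')]$, and write $\mathcal L_t:=\mathcal L_{Q_t}$. The operator $e^{-\mathcal L_{C_t}}$ is Wick ordering with respect to $C_t$. The **grafting** of $G$ onto $F$ at scale $t$ is
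$$
(G\curvearrowright_tF)(\varphi):=F'(\varphi)\Big[\int Q_t(\cdot-x)\,G^x(\varphi)\,dx\Big].
$$
It is a derivation in $F$. We also set $\Gamma_t(F,G):=\mathcal L_t(FG)-F\mathcal L_tG-G\mathcal L_tF$. This contracts one argument of $F$ with one argument of $G$ by means of $Q_t$.

**Proposition 1.** *The following bounds hold for functionals of bounded degree.*

*(i) $\|\mathcal L_tF\|_{t,X}\lesssim\|F\|_{t,X}$ and $\|G\curvearrowright_tF\|_{t,X}\lesssim t^{5/2}\|G\|_t\|F\|_{t,X}$.*

*(ii) For every $M$, and with $w+M$ in place of $w$ on the right hand side,*
$$
\|\Gamma_t(F,G)\|_{t,X\cup Y}\lesssim\big(t/\mathrm{dist}(X,Y)\big)^M\|F\|_{t,X}\|G\|_{t,Y}.
$$

*(iii) For $s\leq t$ and $m,w\geq D+1$,*
$$
\|\pi_DF\|_s\lesssim(t/s)^D\|F\|_t,\qquad\|(1-\pi_D)F\|_t\lesssim(s/t)^{D+\frac12}\|F\|_s .
$$

**Proof –** (i) The test function $Q_t(z-z')$ has bounded norm by (2.2), which gives the first bound. The grafting of $G_l$ onto $F_k$ acts on a symmetric function $g$ as $kF_k(h)$, where
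$$
h(z)=\int Q_t(z_1-x)\,G_l\big(z'\mapsto g(z_2,\dots,z_k,x+z_1',\dots,x+z_l')\big)\,dx .
$$
The weight $W_{t,X}$ of the argument of $g$ is at most $W_{t,X}(z)(1+|z_1-x|/t)W_{t,\{0\}}(z')$. So (2.2) yields $\|h\|_{t,X}\lesssim t^{5/2}\|G\|_t\|g\|_{t,X}$.

(ii) Here $F_k\otimes G_l$ is tested against $g\cdot Q_t(z_1-z_1')$. Use (2.2) and the inequality
$$
\mathrm{dist}(X,Y)/t\leq W_{t,X}(z)\,(1+|z_1-z_1'|/t)\,W_{t,Y}(z').
$$

(iii) Testing against polynomials gives $|\mathrm{co}_B(F)|\lesssim t^{|B|}\|F\|_t$, and the first bound follows from (2.1).

For the second bound take $g$ on $(\mathbb R^3)^k$ with $\|g\|_t\leq1$. If $k/2>D$, then $\|g\|_s\leq(s/t)^{k/2}$, which suffices. Otherwise let $l=\lfloor D-k/2\rfloor$ and let $\tilde g$ be $g$ minus its Taylor polynomial of order $l$. For $|a|>l$ one has $\partial^a\tilde g=\partial^ag$. For $|a|\leq l$, the quantity $t^{k/2+|a|}|\partial^a\tilde g(z)|$ is bounded by a multiple of $(|z|/t)^{l+1-|a|}$ when $|z|\leq t$, and by a multiple of $(|z|/t)^w$ when $|z|\geq t$. Together these bounds give $\|\tilde g\|_s\lesssim(s/t)^{k/2+l+1}$, and $k/2+l+1\geq D+\frac12$. ▷

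We say that an $\epsilon$-dependent family $F_t$ *converges* if, for each fixed $t$ and all large $m,w$, it is Cauchy for the above norms as $\epsilon\to0$.

**Proposition 2.** *Let $D\in\frac12\mathbb Z$, $\eta\in(0,\frac12)$ and $s\in[\epsilon,1]$. For data of bounded degree, the equation*
$$
t\partial_tF_t=\mathcal L_tF_t+S_t,\qquad s\leq t\leq1,
$$
*has a unique solution of bounded degree with prescribed values of $\pi_DF_1$ and $(1-\pi_D)F_s$. If $m,w\geq D+1$ and*
$$
\|S_t\|_t\leq Kt^{-D-\eta},\qquad\|\pi_DF_1\|_1\leq K,\qquad\|(1-\pi_D)F_s\|_s\leq Ks^{-D-\eta},
$$
*then $\|F_t\|_t\lesssim Kt^{-D-\eta}$. If moreover $s=\epsilon$, $(1-\pi_D)F_\epsilon=0$, $K$ is independent of $\epsilon$, and $S_t$ and $\pi_DF_1$ converge, then $F_t$ converges.*

**Proof –** The operator $\mathcal L_t$ lowers the degree by two and $\pi_D$ preserves it, so we argue by downward induction on the degree. In a given degree the right hand side $H_t$ of the equation is already known, and $\|H_t\|_t\lesssim Kt^{-D-\eta}$. The solution is
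$$
F_t=\pi_DF_1-\int_t^1\pi_DH_u\frac{du}u+(1-\pi_D)F_s+\int_s^t(1-\pi_D)H_u\frac{du}u .
$$
By Proposition 1 (iii), the boundary terms are $O(Kt^{-D-\eta})$. The two integrands are bounded by $Kt^{-D-\eta}$ times a multiple of $(t/u)^\eta$ and $(u/t)^{1/2-\eta}$ respectively. This proves the bound. Since $Q_u$ does not depend on $\epsilon<u/2$, the last claim follows by dominated convergence in the same induction. ▷

## 3 – Preparation maps and flows

### 3.1 Definition and properties

A *graded* functional is a sequence $F=(F^{(n)})_{n\geq0}$ of functionals; we call $n$ the *order*. Products, $\Gamma_t$ and grafting extend to graded functionals as they do to formal series. We write $F^{\leq N}:=\sum_{n\leq N}F^{(n)}$, and denote by $\sigma$ the shift $(\sigma F)^{(n)}=F^{(n-1)}$.

A family $F_t$ of graded functionals has **size $\omega$ around $X$** if, for each $n$, the degree of $F_t^{(n)}$ is bounded and
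$$
\|F_t^{(n)}\|_{t,X}\lesssim t^{n-\kappa}\,\omega(t)
$$
for all $m,w$ above a threshold depending on $n$. When $X$ is not mentioned it is $\{0\}$. We first construct the force.

**Proposition 3.** *There is a convergent graded family $f_t$ of size $t^{-5/2}$, with $f^{(0)}=0$, that solves*
$$
t\partial_tf_t=\mathcal L_tf_t-f_t\curvearrowright_tf_t
$$
*on $[\epsilon,1]$ and satisfies $f_\epsilon^{\leq N}=\lambda Z^3+\mu_\epsilon Z$ for all $N\geq2$.*

**Proof –** The grafting term of order $n$ involves only orders smaller than $n$. Apply Proposition 2 inductively with $s=\epsilon$, $D=\frac52-n$ and $\eta$ small. Take the data $(1-\pi_D)f^{(n)}_\epsilon=0$ and
$$
\pi_{3/2}f_1^{(1)}=\lambda Z^3,\qquad\pi_{1/2}f_1^{(2)}=\mu Z .
$$
The source is $O(t^{n-5/2-\kappa})$ by Proposition 1 (i). This gives the size and the convergence.

By uniqueness $f$ is odd in $\varphi$ and $f_t^{(1)}=\lambda(Z^3-3C_t(0)Z)$. We also have $f_\epsilon^{(2)}=\mu'Z$ for some $\mu'$, and $f_\epsilon^{(n)}=0$ for $n\geq3$. Duhamel's formula reads
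$$
f_1^{(2)}=\mu'Z-\int_\epsilon^1e^{\mathcal L_{C_t}}\big(f_t^{(1)}\curvearrowright_tf_t^{(1)}\big)\frac{dt}t .
$$
By Wick's theorem the linear part of the integrand is $18\lambda^2\int Q_tC_t^2\,\varphi$. Hence $\mu=\mu'-6\lambda^2\int C_\epsilon^3$. ▷

A **flow** is a graded solution on $[\epsilon,1]$ of the linear equation
$$
t\partial_tF_t=\mathcal L_tF_t-f_t\curvearrowright_tF_t . \tag{3.1}
$$
The equation is triangular in the order and the degree, so every initial value $F_\epsilon$ determines a unique flow $UF_\epsilon$. The map $U$ is linear. It commutes with $\sigma$, with Euclidean motions and with $\varphi\mapsto-\varphi$. The force $f$ is itself a flow.

**Definition –** *A **preparation map** is a sequence of linear maps $R^{(n)}:\mathcal P\to\mathcal P$ that commute with the $\partial_i$, and such that for every monomial $A$*
$$
R^{(0)}A-A\in\mathcal P_{\leq|A|-\frac12},\qquad R^{(n)}A\in\mathcal P_{\leq|A|-n}.
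$$

We write $RA$ both for the graded functional $(R^{(n)}A)_n$ and for the finite sum of its components.

**Proposition 4.** *There is a unique preparation map $R_\epsilon$ such that the flows $F^A:=UR_\epsilon A$ satisfy, for all monomials $A$ and all $n$,*
$$
\pi_{|A|-n}F_1^{A,(n)}=A\,\mathbf 1_{n=0}. \tag{3.2}
$$
*It commutes with $O(3)$ and with $Z\mapsto-Z$. The flow $F^A$ converges and has size $t^{-|A|}$.*

**Proof –** Apply Proposition 2 at order $n$ with $s=\epsilon$, $D=|A|-n$ and $\eta$ small, and with the data (3.2) and $(1-\pi_D)F^{A,(n)}_\epsilon=0$. The source is $O(t^{n-|A|-\kappa})$ by induction. We obtain a unique solution, which converges and has the stated size, and we set $R_\epsilon A:=F^A_\epsilon$. At order zero,
$$
F_t^{A,(0)}=e^{-\mathcal L_{C_t}}A, \tag{3.3}
$$
which is $A$ plus terms of lower dimension. Extend $\partial_i$ to functionals by $\partial_iF:=\partial_{x_i}F^x|_{x=0}$. This operator maps flows to flows, and $\pi_{D+1}\partial_i=\partial_i\pi_D$. Uniqueness gives $F^{\partial_iA}=\partial_iF^A$. It gives the other symmetries in the same way. ▷

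One has for instance $R_\epsilon Z=Z$ and $R_\epsilon Z^3=Z^3-3C_\epsilon(0)Z+6\lambda\big(\int C_\epsilon^3\big)Z$.

The same graftings act on all roots. Subtracting $\sigma^nF^B$ from a flow at every scale therefore amounts to subtracting the local function $R_\epsilon B$ from its initial value. The next statement shows that such subtractions exhaust any flow that is localised near the origin.

**Proposition 5.** *For every flow $G$ there are unique numbers $c^{B,n}(G)$, indexed by monomials $B$ and $n\in\mathbb N$, such that the flows*
$$
G^D:=G-\sum_{|B|+n\leq D}c^{B,n}(G)\,\sigma^nF^B
$$
*satisfy $\pi_{D-n}G_1^{D,(n)}=0$ for all $n$ and $D$. Suppose that $G$ has size $K$ at one scale $t=r\in[\epsilon,1]$. Then*
$$
|c^{B,n}(G)|\lesssim Kr^{|B|+n-\kappa},
$$
*and for $D\geq-\frac12$ the flow $G^D$ has size $Kr^{-\kappa}(r/t)^{D+\frac12}$ on $[r,1]$.*

**Proof –** There is no condition for $D=-\frac12$. By (3.2), the conditions at level $D+\frac12$ are equivalent to those at level $D$ together with
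$$
c^{B,n}(G)=\mathrm{co}_B\big(G_1^{D,(n)}\big),\qquad|B|+n=D+\tfrac12 . \tag{3.4}
$$
This defines the coefficients recursively.

Assume their bound for $|B|+n\leq D$. By Proposition 4 we then have $\|G_r^{D,(n)}\|_r\lesssim Kr^{n-\kappa}$. Apply Proposition 2 to $G^{D,(n)}$ with $s=r$, with $D-n$ in place of $D$, and with $\eta$ close to $\frac12$. We argue by induction on $n$, using $t^{-\kappa}\leq r^{-\kappa}$ in the source, and get
$$
\|G_t^{D,(n)}\|_t\lesssim Kr^{D+\eta-\kappa}\,t^{n-D-\eta},\qquad r\leq t\leq1 .
$$
This is the announced size. Taking $t=1$ and using (3.4) gives the bound on the coefficients at the next level. ▷

The coefficients are linear in $G$, and they converge if $G$ does. By uniqueness and (3.3),
$$
c^{B,n+1}(\sigma G)=c^{B,n}(G),\qquad c^{B,0}(G)=\mathrm{co}_B\big(G_1^{(0)}\big). \tag{3.5}
$$

We turn to the multiplicativity of $U$. Define the *fusion* of two flows by $F\diamond G:=U(F_\epsilon G_\epsilon)$. This product is associative and commutative. An *envelope* is a positive non-increasing function $\omega$ such that $t^d\omega(t)$ is non-decreasing for some fixed $d$.

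**Proposition 6.** *Let the flows $F$ and $G$ have sizes $\omega$ and $\omega'$ around $X$ and $Y$, for two envelopes $\omega,\omega'$. Let $\epsilon\leq\delta\leq1\wedge\mathrm{dist}(X,Y)$. Then $F\diamond G$ has size $\delta^{-\kappa}(\omega\omega')(t\wedge\delta)$ around $X\cup Y$. It converges if $F$ and $G$ converge and $\omega,\omega',\delta$ do not depend on $\epsilon$.*

**Proof –** All sizes are taken around $X\cup Y$. We start with a remark. Suppose that $H$ solves (3.1) on $[s,s']$ with an additional source $S$, and that $H_s$ and $S$ have size $Kt^\alpha$ for some $\alpha>0$. Then $H$ has size $Kt^\alpha$. Indeed,
$$
\|H^{(n)}_t\|_{t,X\cup Y}\leq\|H^{(n)}_s\|_{s,X\cup Y}+\int_s^t\|u\partial_uH^{(n)}_u\|_{u,X\cup Y}\frac{du}u
$$
holds in each degree. One concludes with Proposition 1 (i), by upward induction on the order and downward induction on the degree.

Since grafting is a derivation, $H:=F\diamond G-FG$ solves (3.1) with source $\Gamma_t(F_t,G_t)$, and $H_\epsilon=0$. By Proposition 1 (ii), the source has size $(t/\delta)^M(\omega\omega')(t)$. For $M$ large and $t\leq\delta$ this is at most $(t/\delta)(\omega\omega')(\delta)$. By the remark, $H$ has the latter size on $[\epsilon,\delta]$. So $F\diamond G$ has size $\omega\omega'$ there.

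On $[\delta,1]$ apply the remark to $F\diamond G$, with $\alpha$ arbitrarily small and $K=\delta^{-\alpha}(\omega\omega')(\delta)$. Convergence follows by dominated convergence in the same inductions. ▷

**Corollary 7.** *Let the flows $F^1,\dots,F^q$ have envelopes $\omega_j$ for sizes, around sets $X_j$. Let $\epsilon\leq\delta_j\leq1\wedge\min_{l\neq j}\mathrm{dist}(X_j,X_l)$. Then $F^1\diamond\dots\diamond F^q$ has size*
$$
\prod_j\delta_j^{-\kappa}\,\omega_j(t\wedge\delta_j)
$$
*around $\bigcup_jX_j$.*

**Proof –** Start from the groups $X_1,\dots,X_q$, and repeatedly merge two groups at minimal distance. The successive distances do not decrease, and $X_j$ is first merged at a distance at least $\delta_j$. So when two groups merge, their distance $\delta$, truncated at $1$, satisfies $\delta\geq\delta_j$ for all their members $j$. The claimed bound holds for each single flow. Proposition 6 propagates it through each merger, since $t\wedge\delta\wedge\delta_j=t\wedge\delta_j$. ▷

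### 3.2 Expectations associated to flows

Fix a sequence of measures (1.1) that defines a state. Under $\mathbb P_0$, let $(\varphi_t)_{\epsilon\leq t\leq1}$ be the centred Gaussian process that starts from $\varphi_1=0$, has independent increments as $t$ decreases, and is such that $\varphi_t$ has the periodisation of $C_t$ for covariance. It takes values in a finite dimensional space of trigonometric polynomials.

Let $\mathbb P$ be $\mathbb P_0$ weighted by the density in (1.1), evaluated at $\varphi_\epsilon$. Then $\mathbb P$ is translation invariant, and $\varphi_\epsilon$ has law $\nu_{\epsilon,L,\mu}$. Write $\|\cdot\|_p$ for the norm of $L^p(\mathbb P)$ and $\mathbb E_t$ for the conditional expectation given $(\varphi_u)_{u\geq t}$. Set
$$
b_t:=\mathbb E_t\big[\lambda\varphi_\epsilon^3+\mu_\epsilon\varphi_\epsilon\big].
$$
The density process of $\mathbb P$ is a function of $\varphi_t$ with logarithmic gradient $-b_t$. Girsanov's theorem gives
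$$
\varphi_s=\varphi_t-\int_s^tQ_u*b_u\,\frac{du}u+\beta_s-\beta_t,\qquad s\leq t, \tag{3.6}
$$
where the martingale $\beta$ has under $\mathbb P$ the law that $\varphi$ has under $\mathbb P_0$.

For a function $h$ on $\mathbb R^3$, denote by $|h|_t$ the norm $\|h\|_{t,X}$ taken with $w=1$. If $F$ has degree at most $k\leq w$, then
$$
|F(\varphi)|\leq\|F\|_{t,X}(1+|\varphi|_t)^k,\qquad|F'(\varphi)[h]|\leq k\|F\|_{t,X}(1+|\varphi|_t)^k\,|h|_t . \tag{3.7}
$$
Let $h$ be a stationary random field and $p>3$. Apply Sobolev's inequality on cubes of side $t$ and sum over the cubes. This gives
$$
\big\||h|_t\big\|_p\lesssim\max_{|a|\leq m+1}t^{\frac12+|a|}\|\partial^ah(0)\|_p,\qquad\text{hence}\qquad\big\||Q_t*h|_t\big\|_p\lesssim t^{5/2}\|h(0)\|_p , \tag{3.8}
$$
with constants that depend on $X$ only through its cardinality.

**Proposition 8.** *For all $p<\infty$ one has $\big\||\varphi_t|_t\big\|_p+\big\||Q_t*b_t|_t\big\|_p\lesssim t^{-\kappa}$.*

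**Proof –** By (3.8) it suffices to bound the derivatives of order $a$ at the origin by $t^{-1/2-|a|-\kappa}$ in $L^p$. A periodic centred Gaussian field with covariance at most $C_t$ satisfies these bounds.

Let $t>2\epsilon$. Under $\mathbb P_0$ the field $\varphi_t-\theta_t\varphi_\epsilon$ is independent of $\varphi_\epsilon$ and Gaussian, with covariance $(1-\theta_t)C_t$. The same is thus true under $\mathbb P$. The field $\theta_t\varphi_\epsilon$ is controlled by (1.2), so the bound on $\varphi_t$ follows.

Since $b$ is a martingale, (3.6) gives $\varphi_t-\mathbb E_t\varphi_\epsilon=(C_\epsilon-C_t)*b_t$, which is Tweedie's formula. Therefore
$$
Q_t*b_t=\vartheta\big(t^2(1-\Delta)\big)\big(\varphi_t-\mathbb E_t\varphi_\epsilon\big),\qquad\vartheta(s):=\frac{-2s\chi'(s)}{1-\chi(s)}.
$$
The function $\vartheta$ vanishes for $s\geq1$, and it is smooth on $[0,\infty)$ because $\chi'(0)<0$. We conclude with (1.2) and the conditional Jensen inequality.

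Let $t\leq2\epsilon$. The field $\varphi_\epsilon$ has frequencies $O(1/\epsilon)$, so (1.2) bounds its derivatives pointwise. As $|\mu_\epsilon|\lesssim1/\epsilon$, we get $\|b_t(0)\|_p\lesssim\epsilon^{-3/2-\kappa}$. The bound on $Q_t*b_t$ follows from (3.8), and the bound on $\varphi_t$ from (3.6) with $s=\epsilon$. ▷

**Theorem 9.** *Let $F$ be a flow of size $Kt^{-d}$ around a set $X$ of bounded cardinality, and let $N\geq\max(2,d)$. Then, for all $p<\infty$ and $t\in[\epsilon,1]$,*
$$
\big\|\mathbb E_t\big[F_\epsilon^{\leq N}(\varphi_\epsilon)\big]-F_t^{\leq N}(\varphi_t)\big\|_p\lesssim Kt^{N+1-d-\kappa}.
$$
*In particular $\big|\mathbb E\,F_\epsilon^{\leq N}(\varphi_\epsilon)\big|\lesssim K$.*

When $L\to\infty$, it is understood that $L$ is large enough for $X$ to lie in $[-L/4,L/4]^3$.

**Proof –** We may take $p>3$. Define the stationary field $e_u(x):=b_u(x)-(f_u^{\leq N})^x(\varphi_u)$. Itô's formula, (3.6) and (3.1) give
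$$
\mathbb E_t\big[F_\epsilon^{\leq N}(\varphi_\epsilon)\big]-F_t^{\leq N}(\varphi_t)=\int_\epsilon^t\mathbb E_t\Big[\mathcal E_u(\varphi_u)-(F_u^{\leq N})'(\varphi_u)[Q_u*e_u]\Big]\frac{du}u, \tag{3.9}
$$
where
$$
\mathcal E_u:=\mathcal L_{\tilde Q_u}F_u^{\leq N}-\sum_{n,n'\leq N<n+n'}f_u^{(n')}\curvearrowright_uF_u^{(n)},\qquad\tilde Q_u:=\sum_{v\in L\mathbb Z^3\setminus\{0\}}Q_u(\cdot+v).
$$

• We first bound $\mathcal E_u$. The set $X$ stays at a distance bounded below from its translates by $v\in L\mathbb Z^3\setminus\{0\}$. So
$$
1/u\lesssim W_{u,X}(z,z')^2\,(1+|z-z'+v|/u).
$$
By (2.2), the test function $\tilde Q_u(z-z')$ has norm $O(u^M)$ for $w=2M$, where $M$ is arbitrary. The grafting terms have norm $O(Ku^{N+1-d-\kappa})$ by Propositions 1 and 3. With (3.7) and Proposition 8 we obtain
$$
\|\mathcal E_u(\varphi_u)\|_p\lesssim Ku^{N+1-d-\kappa}. \tag{3.10}
$$

• We next show that
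$$
\|e_t(0)\|_p\lesssim t^{N-\frac32-\kappa}. \tag{3.11}
$$
Take $F=f$ and $d=\frac52$ in (3.9) and (3.10). By Proposition 3 the left hand side of (3.9) is $e_t(0)$. Since $f^{(0)}=0$, we have
$$
\big|(f_u^{\leq N})'(\varphi_u)[Q_u*e_u]\big|\lesssim u^{-\frac32-\kappa}\,Y_u\,|Q_u*e_u|_u,\qquad Y_u:=(1+|\varphi_u|_u)^k,
$$
where $k$ bounds the degree of $f^{\leq N}$. For every $M$,
$$
Y_u\leq u^{-1/4}+u^{M/4}\,Y_u^{M+1}.
$$
By (3.8), the first term contributes at most a multiple of $u^{1/2}\|e_u(0)\|_p$ in $L^p$.

For the second term, Proposition 8 together with (3.7) and (3.8) shows that $Y_u$ and $|Q_u*e_u|_u$ are $O(u^{-\kappa})$ in every $L^{p'}$. Its contribution is thus $O(u^{M/4-3/2-\kappa})$. Taking $M=4N$ we arrive at
$$
\|e_t(0)\|_p\lesssim t^{N-\frac32-\kappa}+\int_\epsilon^tu^{-1/2}\|e_u(0)\|_p\,du .
$$
The left hand side is bounded for each fixed $\epsilon$, and Gronwall's lemma gives (3.11).

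• For a general $F$, the bounds (3.7), (3.8), (3.11) and Hölder's inequality show that the second term in the integrand of (3.9) is $O(Ku^{-d-\kappa}u^{5/2}u^{N-3/2})$ in $L^p$. Integrating this bound and (3.10) proves the first claim. The second claim is the case $t=1$, as $\varphi_1=0$. ▷

## 4 – Composite fields and their products

We can now state and prove the main results. Throughout this section $\lambda>0$ is arbitrary and a state is fixed. For distinct points $y_1,\dots,y_q$ we set
$$
\delta_j:=1\wedge\min_{l\neq j}|y_j-y_l| .
$$

**Theorem 10.** *For all $A_1,\dots,A_q\in\mathcal P$ and all distinct points $y_1,\dots,y_q$, the limit*
$$
\Big\langle\prod_j[A_j](y_j)\Big\rangle:=\lim_{\epsilon\to0}\int\prod_j(R_\epsilon A_j)^{y_j}\,d\nu_{\epsilon,L,\mu}
$$
*exists and is a smooth function of the points. One has $\partial_i[A]=[\partial_iA]$. The correlations of $[Z]$ are the Schwinger functions of the state at distinct points.*

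**Proof –** By linearity we may assume that the $A_j$ are monomials. Let $G$ be the fusion of the flows $(F^{A_j})^{y_j}$. By Propositions 4 and 6 and Corollary 7, it converges and has size $Kt^{-d}$, with $d=\sum|A_j|$ and $K=\prod\delta_j^{-|A_j|-\kappa}$. For $N$ large, $G_\epsilon^{\leq N}$ is the integrand in the statement. By Theorem 9 its expectation differs from $\mathbb E\,G_t^{\leq N}(\varphi_t)$ by $O(Kt^{1/2})$, uniformly in $\epsilon$.

Fix $t$. The field $\varphi_t$ is the sum of $\theta_t\varphi_\epsilon$ and an independent Gaussian field, so it converges in law in $C^\infty(\mathbb R^3)$. The moments of $|\varphi_t|_t$ are bounded and $G_t^{\leq N}$ converges. Hence $\mathbb E\,G_t^{\leq N}(\varphi_t)$ converges. Letting $t\to0$ proves that the limit exists.

Since $R_\epsilon$ commutes with the $\partial_i$, the derivatives of the cut-off correlations are again cut-off correlations. By Theorem 9 they are locally bounded uniformly in $\epsilon$. The convergence therefore holds locally uniformly with all derivatives. The last claim follows from $R_\epsilon Z=Z$ and (1.2). ▷

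We write $\phi$ for $[Z]$. Let $\mathbf A=(A_1,\dots,A_k)$ be monomials, and let $\mathbf x=(x_1,\dots,x_k)$ be distinct points. Let $G_{\mathbf A,\mathbf x}$ be the fusion of the flows $(F^{A_i})^{x_i}$. It converges, so we can define
$$
c^{B,n}_{\mathbf A}(\mathbf x):=\lim_{\epsilon\to0}c^{B,n}(G_{\mathbf A,\mathbf x}),
$$
and, for $D\in\frac12\mathbb N$, the remainder
$$
\mathrm{Rem}^D_{\mathbf A,\mathbf x}(y):=\prod_i[A_i](y+x_i)-\sum_{|B|+n\leq D}c^{B,n}_{\mathbf A}(\mathbf x)\,[B](y).
$$
We also set
$$
r(\mathbf x):=\max_i|x_i|,\qquad\ell_i:=r(\mathbf x)\wedge\min_{l\neq i}|x_i-x_l|,\qquad K_{\mathbf A}(\mathbf x):=\prod_i\ell_i^{-|A_i|-\kappa}.
$$

**Theorem 11.** *(i) The functions $c^{B,n}_{\mathbf A}$ are smooth, $O(3)$-covariant and independent of the state. They are homogeneous polynomials of degree $n$ in $(\lambda,\mu)$, where $\mu$ has degree two. For $n=0$ they are the coefficients of the free field of mass one. For $0<r(\mathbf x)\leq1$,*
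$$
|c^{B,n}_{\mathbf A}(\mathbf x)|\lesssim K_{\mathbf A}(\mathbf x)\,r(\mathbf x)^{|B|+n}.
$$

*(ii) Let $0\leq q'\leq q$. For $j\leq q'$ take $\mathbf A_j,\mathbf x_j,D_j$ as above, with $0<r(\mathbf x_j)\leq\delta_j/4$. For $j>q'$ take monomials $B_j$. Then*
$$
\Big|\Big\langle\prod_{j\leq q'}\mathrm{Rem}^{D_j}_{\mathbf A_j,\mathbf x_j}(y_j)\prod_{j>q'}[B_j](y_j)\Big\rangle\Big|\lesssim\prod_{j\leq q'}K_{\mathbf A_j}(\mathbf x_j)\Big(\frac{r(\mathbf x_j)}{\delta_j}\Big)^{D_j+\frac12}\prod_{j>q'}\delta_j^{-|B_j|-\kappa}. \tag{4.1}
$$

**Proof –** (i) Write $G=G_{\mathbf A,\mathbf x}$, $r=r(\mathbf x)$, $K=K_{\mathbf A}(\mathbf x)$ and $d=\sum|A_i|$. Apply Corollary 7 with the lengths $\ell_i$. It shows that $G$ has size $K(1\vee r/t)^d$ around $\{x_1,\dots,x_k\}$. By (2.1), $G$ has size $K$ around $\{0\}$ at the scale $t=r$. Proposition 5 then gives the bound on the coefficients, the factors $r^{-\kappa}$ being absorbed in $K$.

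Differentiating in $x_i$ replaces $A_i$ by one of its derivatives, so smoothness follows as in Theorem 10. Flows do not involve $L$, and any two sequences $(\epsilon_j,\mu_j)\to(0,\mu)$ can be interlaced. So the limits do not depend on the state. Covariance and homogeneity in $(\lambda,\mu)$ are preserved at each step of the constructions of Section 3.1.

By (3.3),
$$
G_1^{(0)}=e^{\mathcal L_{C_\epsilon}}\prod_i\big(e^{-\mathcal L_{C_\epsilon}}A_i\big)^{x_i}.
$$
This is the sum of all Wick contractions of $\prod_iA_i^{x_i}$ between different points. Away from the origin, $C_\epsilon$ tends to $C(x):=e^{-|x|}/4\pi|x|$ with all its derivatives. By (3.5), the $c_{\mathbf A}^{B,0}$ are the free field coefficients.

(ii) For $|B|+n\leq D$, the flow $c^{B,n}(G)\sigma^nF^B$ has size $K(r/t)^{|B|+n}$. We use this bound and the size of $G$ for $t\leq r$, and Proposition 5 for $t\geq r$. We find that $G^D$ has size
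$$
\omega(t)=K\,(r/t)^{D+\frac12}\,(1\vee r/t)^d
$$
around $\{0,x_1,\dots,x_k\}$, on the whole of $[\epsilon,1]$. This function is an envelope.

For each $j\leq q'$ take such a flow, and for each $j>q'$ take the flow $F^{B_j}$, with envelope $t^{-|B_j|}$. Translate the $j$-th flow to $y_j$, and denote its envelope by $\omega_j$. The set around which it is localised lies at distance at least $\delta_j/2$ from the other sets.

By Corollary 7, the fusion of these flows has size $t^{-d'}\prod_j\delta_j^{-\kappa}\omega_j(\delta_j)$ for some fixed $d'$. Its initial value has finitely many non-zero orders, and their sum is the cut-off version of the product in (4.1). Theorem 9 bounds the expectation of that sum by a multiple of $\prod_j\delta_j^{-\kappa}\omega_j(\delta_j)$, which is the right hand side of (4.1). We let $\epsilon\to0$ using Theorem 10. ▷

By (i), the bound (4.1) is unchanged if finitely many terms with $|B|\leq D<|B|+n$ are added to a remainder. On any finite set of fields one may thus use coefficients $\sum_{n\leq N}c_{\mathbf A}^{B,n}$ that do not depend on $D$. Increments $[A](y+x)-[A](y)$ are integrals of the fields $[\partial_iA]$, so they are controlled by (4.1) as well. For $k=2$ we obtain the enhanced factorised nearest neighbour bound of [Ab] for this model, with any exponent $\gamma<\frac12$.

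It remains to see which composite fields are distinct. Call $A\in\mathcal P$ *null* if $\langle[A](0)\,S\rangle=0$ for every product $S$ of composite fields at distinct non-zero points. Denote by $\mathcal N$ the space of null elements. It is stable under the finite group $\mathcal G$ generated by $Z\mapsto-Z$ and the symmetries of the cube, because the measures (1.1) are invariant under $\mathcal G$.

Let $\mathcal I$ be the ideal generated by the $\partial^a\Delta Z$. Choose a $\mathcal G$-stable complement $\mathcal H$ of $\mathcal I$, spanned by elements that are homogeneous in both degree and dimension. The next statement says that $\Phi^4_3$ has, up to each dimension, as many independent fields as the free theory.

**Theorem 12.** *One has $\mathcal P=\mathcal H\oplus\mathcal N$. If $A\in\mathcal I$ has dimension $D$, then the element $h\in\mathcal H$ such that $A+h\in\mathcal N$ belongs to $\mathcal P_{\leq D-\frac12}$.*

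**Proof –** • We show that $\mathcal H\cap\mathcal N=0$. Suppose that $A\neq0$ lies in this intersection. Let $D$ be its top dimension, and let $A_*$ be its component of lowest degree $k$ among those of dimension $D$. Non-zero constants are not null, so $k\geq1$.

Set $g_y:=1/4\pi|\cdot-y|$. Apply Theorem 11 to each monomial of $A$, keeping only the term $(B,n)=(1,0)$ in the expansion. For distinct non-zero $y_i$ this gives
$$
0=\lim_{r\to0}r^{D+k/2}\Big\langle[A](0)\prod_{i\leq k}\phi(ry_i)\Big\rangle=k!\,A_*(g_{y_1}\otimes\dots\otimes g_{y_k}).
$$
By continuity, the polynomial $A_*$ vanishes on the linear span of the jets at $0$ of the functions $g_y$. It therefore belongs to the ideal generated by the linear forms $P(\partial)Z$ that vanish on this span. For such a form, $P(\partial)g_0$ is supported at the origin, so $P(\partial)$ is divisible by $\Delta$. Thus $A_*\in\mathcal I\cap\mathcal H=0$, a contradiction.

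• We now produce relations. Choose a basis $\mathcal A$ of $\mathcal I$ made of elements $A=-\tilde A\,\partial^a\Delta Z$, with $\tilde A$ a monomial. Let $J:=(1-\Delta)C_\epsilon$. Let $E^A$ be the flow with initial value
$$
E^A_\epsilon:=\tilde A\cdot\partial^a\Big(Z-\Delta Z+\int J(x)f_\epsilon^x\,dx\Big)-\tilde A'\big[(\partial^aJ)(-\,\cdot)\big],
$$
in which the terms without $f_\epsilon$ have order $0$. It has size $\epsilon^{-|A|}$ at the scale $t=\epsilon$. Its component of order $0$ is, at all scales, $A$ plus an element of $\mathcal P_{\leq|A|-1/2}$.

Let $S_\epsilon$ be the cut-off version of a product $S$. Gaussian integration by parts in (1.1) reads
$$
\mathbb E\Big[\big((1-\Delta)\varphi_\epsilon+J*(\lambda\varphi_\epsilon^3+\mu_\epsilon\varphi_\epsilon)\big)(x)\,H(\varphi_\epsilon)\Big]=\mathbb E\Big[H'(\varphi_\epsilon)\big[J^L(x-\cdot)\big]\Big],
$$
where $J^L$ is the periodisation of $J$. Apply $\partial^a$ at $x=0$, with $H=\tilde AS_\epsilon$. Away from the origin, $J$ and its derivatives are smaller than any power of $\epsilon$ and decay rapidly. All the other factors have moments bounded by powers of $1/\epsilon$. Summing over the orders, we get for every $M$
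$$
\mathbb E\big[E_\epsilon^AS_\epsilon\big]=O(\epsilon^M). \tag{4.2}
$$

• Fix $A\in\mathcal A$ of dimension $D$. For a flow $E$ set $c^n(E):=\sum_{|B|\leq D-n}c^{B,n}(E)B$. Start from $E=E^A$. Go through the pairs $(A_1,n)\neq(A,0)$ with $A_1\in\mathcal A$ and $|A_1|+n\leq D$, by increasing $n$ and then by decreasing $|A_1|$. At each step subtract $\alpha\,\sigma^nE^{A_1}$ from $E$, where $\alpha$ is the coordinate of $c^n(E)$ along $A_1$ in the decomposition $\mathcal P=\mathcal H\oplus\mathcal I$.

By (3.5), this cancels that coordinate and leaves the earlier ones unchanged. Proposition 5 gives $|\alpha|\lesssim\epsilon^{|A_1|+n-D-\kappa}$. So $E$ keeps size $\epsilon^{-D}$ at the scale $\epsilon$, and it still satisfies (4.2). At the end of the procedure,
$$
\sum_nc^n(E)=A+h_\epsilon,\qquad h_\epsilon\in\mathcal H\cap\mathcal P_{\leq D-\frac12}.
$$
By Proposition 5 with $r=\epsilon$, the remainder $E^D$ has size $\epsilon^{1/2-\kappa}t^{-D-1/2}$. Corollary 7, Theorem 9 and (4.2) then give, for every $S$,
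$$
\mathbb E\big[R_\epsilon(A+h_\epsilon)\,S_\epsilon\big]\longrightarrow0. \tag{4.3}
$$

By the first step, finitely many of the linear forms $h\mapsto\langle[h](0)S\rangle$ make up a basis of the dual of $\mathcal H\cap\mathcal P_{\leq D-1/2}$. Their cut-off versions converge by Theorem 10. So (4.3) forces $h_\epsilon$ to converge to some $h$, and it then shows that $A+h\in\mathcal N$. ▷

**Corollary 13.** *There are real constants $a,b$ such that the symmetric tensor*
$$
T_{ij}:=\Big[\partial_iZ\,\partial_jZ-\delta_{ij}\Big(\tfrac12|\nabla Z|^2+\tfrac a2Z^2+\tfrac b4Z^4\Big)\Big]
$$
*satisfies $\sum_j\partial_jT_{ij}=0$ in all correlations at distinct points. It generates translations in the following sense. Let $\Omega$ be a smooth bounded domain with outer normal $\mathbf n$, let $y_1,\dots,y_q\in\Omega$ be distinct, and let $S$ be a product of composite fields at distinct points outside $\overline\Omega$. Then*
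$$
\sum_j\int_{\partial\Omega}\Big\langle T_{ij}(x)\prod_l\phi(y_l)\,S\Big\rangle\,\mathbf n_j(x)\,dx=-\sum_l\frac{\partial}{\partial y_l^i}\Big\langle\prod_{l'}\phi(y_{l'})\,S\Big\rangle .
$$

**Proof –** Apply Theorem 12 to $-\partial_iZ\,\Delta Z$, which has dimension $4$. The resulting elements $h_i$ are unique, so they are even in $Z$ and transform as a vector under the symmetries of the cube. They have dimension less than $4$. The only possibility is
$$
h_i=aZ\partial_iZ+bZ^3\partial_iZ .
$$
With these constants, $\sum_j\partial_jT_{ij}=[\partial_iZ\Delta Z-h_i]$ vanishes in all correlations.

By the divergence theorem we may replace $\partial\Omega$ by spheres of small radius $r$ around the points $y_l$. Expand $T_{ij}(y_l+x)\phi(y_l)$ using Theorem 11 with $D=\frac32$. The remainder is $O(r^{-3/2-\kappa})$, so its flux tends to $0$. By the symmetry $Z\mapsto-Z$, only $B=Z$, $B=Z^3$ and $B=\partial_kZ$ occur in the expansion. The coefficients of $Z$ and $Z^3$ are even functions of $x$ and have no flux. The coefficient of $\partial_kZ$ has order $n=0$, and it equals
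$$
\delta_{jk}\,\partial_iC(x)+\delta_{ik}\,\partial_jC(x)-\delta_{ij}\big(\partial_kC(x)+a\,x_kC(x)\big).
$$
Its contraction with $x_j/r$ is $-\delta_{ik}/4\pi r^2+O(1)$, so its flux tends to $-\delta_{ik}$. ▷
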